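\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pt}{\mathcal{P}}
\newcommand{\Rt}{\mathcal{R}}
\newcommand{\Gt}{\mathcal{G}}
\newcommand{\Ht}{\mathcal{H}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Dt}{\mathcal{D}}
\newcommand{\Ut}{\mathcal{U}}
\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\gb}{\mathbf{g}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\SQ}{\mathrm{SQ}}
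\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\lo}[1]{\langle#1\rangle}

\begin{document}
\title{Basic sequences in quotients of Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $1<p<\infty$, every infinite-dimensional subspace of a quotient of $L_p$ contains a copy of $\ell_r$ for some $r$ between $p$ and $2$. This extends Aldous' theorem from subspaces to quotients. It follows that every infinite-dimensional subspace of $L_1$ has a quotient isomorphic to some $\ell_r$, and that every infinite-dimensional quotient of a $C(K)$-space contains $c_0$ or some $\ell_r$. We also show that every normalized weakly null sequence in a quotient of $L_p$ has a symmetric subsequence. The results apply to reflexive variable exponent Lebesgue spaces whose exponent stays on one side of $2$.
\end{abstract}
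\maketitle

\section{Introduction}\noindent
Tsirelson \cite{Tsirelson} showed that an infinite-dimensional Banach space need not contain $c_0$ or any $\ell_r$. Since then, it has been a basic task to decide which of the spaces that arise from classical ones do contain such a copy. For subspaces of Lebesgue spaces the answer is known. Kadec and Pe{\l}czy\'nski \cite{KP} proved that every infinite-dimensional subspace of $L_p$, $p>2$, contains $\ell_2$ or $\ell_p$. The range $1\le p<2$ is much deeper. It was settled by Aldous \cite{Aldous}, who proved that every infinite-dimensional subspace of $L_1$ contains some $\ell_r$. Krivine and Maurey \cite{KM} extended this theorem to stable Banach spaces, and Guerre and Levy \cite{GL} showed that $r$ can be taken to be the type index of the subspace.

A finer problem is to describe all the subsymmetric basic sequences of a space. For $L_p$, $1\le p<2$, these include many Orlicz sequence spaces \cite{BDC}, and the symmetric ones are averages of Orlicz spaces \cite{DC}. Recently, Ansorena and Bello \cite{AB} took up this problem for Lebesgue spaces with a bounded variable exponent. They found the subsymmetric sequences when the exponent is at least $2$, and they proved that the complemented ones always span $\ell_r$-spaces.

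Much less is known about quotients. Subspaces of quotients of $\ell_p$ contain $\ell_p$ by a theorem of Johnson and Zippin \cite{JZ}, and those of $\ell_p\oplus\ell_2$ were studied by Johnson and Odell \cite{JO}. For $1<p<2$, a quotient of $L_p$ contains $\ell_p$ or $\ell_2$, because the copies found in \cite{KP} are complemented. This argument does not dualize Aldous' theorem, since a reflexive subspace of $L_1$ may have no complemented copy of any $\ell_r$ (see \cite[Chapter 4]{LT}). Nor is it clear that stability passes from $L_p$ to its quotients. For general quotients of $L_p$, $p>2$, the closest result we know is Odell's theorem \cite{Odell}, which provides unconditional basic sequences. As far as we are aware, it has remained open whether these quotients must contain some $\ell_r$, or even a subsymmetric basic sequence.

We answer both questions, for the whole class of subspaces of quotients of $L_p$, $1<p<\infty$. Theorem~\ref{thm:symmetric} says that every normalized weakly null sequence in such a space has a symmetric subsequence. Our main result, Theorem~\ref{thm:main}, says that every infinite-dimensional space in this class contains $\ell_r$ for some $r$ between $p$ and $2$. Every such $r$ occurs, and both theorems fail for $p=1$, since Tsirelson's space is a quotient of $L_1$. We deduce that every infinite-dimensional subspace of $L_1$ has a quotient isomorphic to some $\ell_r$, and that every infinite-dimensional quotient of a $C(K)$-space contains $c_0$ or some $\ell_r$.

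A vector in a quotient has no distribution, so we cannot use random measures. We attach to it instead a concave function of a weight, which we call a profile, and which records the smallest weighted $L_2$-norm of its liftings. Sums of unconditional vectors then correspond to sums of profiles. The copy of $\ell_r$ comes from a sequence of almost homogeneous profiles whose optimal weights converge in norm.

Several ideas are borrowed. Weights are used as in Maurey's factorization theory \cite{Maurey}. Proposition~\ref{prop:decoupling} is modelled on Davis' decomposition \cite{Davis} and on decoupling of tangent sequences \cite{KW}. Averaging over scales to obtain approximate eigenvectors goes back to \cite{Krivine}, and we work at an extreme exponent as in \cite{GL}. The combination of a minimal class with a point of continuity is due to \cite{Aldous,KM}. What takes the place of stability here is a law of large numbers for profiles, formulated through a quantitative version of Mosco convergence \cite{Mosco}.

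Section~\ref{sec:SQ} collects background on quotients of Lebesgue spaces, and Section~\ref{sec:profiles} introduces profiles. Subsymmetric sequences are treated in Section~\ref{sec:subsymmetric}. Section~\ref{sec:compactness} proves a compactness theorem for optimal weights, from which the main results are derived in Section~\ref{sec:lr}.

\section{Subspaces of quotients of Lebesgue spaces}\label{sec:SQ}\noindent
Scalars are real, subspaces are closed, $L_p$ stands for $L_p[0,1]$, and $p'$ is the conjugate exponent of $p$. A basic sequence is \emph{symmetric} if it is equivalent to all its permutations, and \emph{subsymmetric} if it is unconditional and equivalent to all its subsequences. Unless we say otherwise, the constants denoted by $C$, and those implicit in $\approx$ and $O(1)$, depend only on $p$.

Let $1<p<\infty$. An \emph{$\SQ_p$-space} is a space isomorphic to a subspace of a quotient of some $L_p(\mu)$ or, equivalently, to a quotient of a subspace of some $L_p(\mu)$. Subspaces and quotients of $\SQ_p$-spaces are $\SQ_p$-spaces, and their duals are $\SQ_{p'}$-spaces. A separable $\SQ_p$-space embeds into a quotient of $L_p$. Indeed, almost optimal liftings of a dense sequence generate a separable sublattice of $L_p(\mu)$, which is isometric to a subspace of $L_p$.

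Since the Haar system is an unconditional basis of $L_p$, the next theorem applies to its quotients.

\begin{theorem}[\cite{Odell}]\label{thm:Odell}
If $X$ is a quotient of a Banach space with a shrinking unconditional basis, then every normalized weakly null sequence in $X$ has an unconditional basic subsequence.
\end{theorem}

The following two lemmas are standard.

\begin{lemma}\label{lem:lifting}
Let $1<p<\infty$, let $Q\colon L_p\to X$ be the quotient map onto a quotient $X$ of $L_p$, and let $(\varepsilon_n)$ be independent random signs. For all $x_1,\dots,x_k\in X$,
\[
\Big(\EE\Big\lVert\sum_n\varepsilon_nx_n\Big\rVert^p\Big)^{1/p}\approx
\inf\Big\{\Big\lVert\Big(\sum_nf_n^2\Big)^{1/2}\Big\rVert_p\colon Qf_n=x_n\text{ for all }n\Big\}.
\]
\end{lemma}

\begin{proof}
Khintchine's inequality bounds the left side by a multiple of the right side. Conversely, for each choice of signs pick a lifting $F(\varepsilon)$ of $\sum_n\varepsilon_nx_n$ of minimal norm, and set $f_n=\EE\,\varepsilon_nF(\varepsilon)$. Then $Qf_n=x_n$. Khintchine's inequality in $L_{p'}$ and duality give $(\sum_nf_n^2)^{p/2}\le C\,\EE\abs{F}^p$ pointwise. It remains to integrate.
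\end{proof}

Let $P$ be a measurable function on a $\sigma$-finite measure space, with essential infimum $P^->1$ and essential supremum $P^+<\infty$. The variable exponent Lebesgue space $L_P$ is defined by the modular $\rho(f)=\int\abs{f}^P$ and carries the associated Luxemburg norm.

\begin{lemma}\label{lem:variable}
If $P^+\le2$ or $P^-\ge2$, then $L_P$ is an $\SQ_p$-space for some $1<p<\infty$.
\end{lemma}

\begin{proof}
By duality we may assume that $P^+\le2$. We follow \cite{BDC}. The function $e^{-\rho}$ is continuous and positive definite on $L_P$, so there is a linear map $f\mapsto\xi_f$ into a space of random variables with $\EE e^{i\xi_f}=e^{-\rho(f)}$. For $1<p<P^-$,
\[
\EE\abs{\xi_f}^p=c_p\int_0^\infty\big(1-e^{-\rho(tf)}\big)\,t^{-1-p}\,dt.
\]
If $f$ has norm one, then $\rho(tf)$ lies between $t^{P^-}$ and $t^2$. Hence the integral is bounded above and away from zero, and $f\mapsto\xi_f$ is an isomorphic embedding into an $L_p$-space.
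\end{proof}

\section{Profiles}\label{sec:profiles}\noindent
Our theorems are trivial for $p=2$. From now on we fix $p\in(1,\infty)\setminus\{2\}$ and put
\[
\sigma=\operatorname{sign}(p-2),\qquad s=\frac{p}{\abs{p-2}}.
\]
Thus $1<s<\infty$ and $1-\sigma/s=2/p$. Let $\Pt$ be the cone of nonnegative functions in $L_s$, whose elements we call \emph{weights}. The norm of a weight is its $L_s$-norm, and $B=\{v\in\Pt\colon\norm{v}\le1\}$. The set $B$ is weakly compact and weakly metrizable.

To treat both signs at once, we write
\[
\lo{a}=\sigma\log\abs{a}\quad\text{whenever }\sigma a>0.
\]
This is an increasing function of $a$. If $\lo{a_i}\le\lo{b_i}+\delta$ for all $i$, then $\lo{\sum_ia_i}\le\lo{\sum_ib_i}+\delta$.

\begin{definition}
A \emph{profile} is a continuous, concave, nondecreasing function $h\colon\Pt\to\RR$ such that $\sigma h>0$ and
\begin{equation}\label{eq:elastic}
h(tv)\ge t^\sigma h(v),\qquad v\in\Pt,\ 0<t\le1.
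\end{equation}
\end{definition}

Sums and positive multiples of profiles are profiles. A profile is weakly upper semicontinuous, so we may set $N(h)=\max_Bh$. Inequality \eqref{eq:elastic} says that $\lo{h(tv)}\ge\lo{h(v)}+\log t$. Hence, if $N(h)=h(v)$ with $v\in B$, and $0<t\le1\le R$, then
\begin{equation}\label{eq:size}
\begin{aligned}
\lo{h(u)}&\le\lo{N(h)}+\log R&&\text{for }u\in RB,\\
\lo{h(u)}&\ge\lo{N(h)}+\log t&&\text{for }u\ge tv.
\end{aligned}
\end{equation}

For a nondecreasing function $h\colon\Pt\to[-\infty,\infty)$ and $A,t>0$, define
\begin{gather*}
M_A(h)=\sup_{v\in\Pt}\big(h(v)-A\norm{v}^s\big),\qquad M(h)=M_1(h),\\
(t\star h)(v)=t\,h(t^{-1/s}v),\qquad
\Rt h(v)=\sup_{w\in\Pt}\big(h(v+w)-\norm{w}^s\big).
\end{gather*}
We set $0\star h=0$. The operation $t\star{}$ is additive, maps profiles to profiles, and satisfies $t\star(t'\star h)=(tt')\star h$. Moreover,
\begin{equation}\label{eq:rules}
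\begin{gathered}
M(t\star h)=tM(h),\qquad \Rt(t\star h)=t\star\Rt h,\qquad \Rt h(0)=M(h),\\
M(\Rt h)=M_{2^{1-s}}(h),\qquad \sum_nh_n\le\sum_n\Rt h_n\le\Rt\Big(\sum_nh_n\Big).
\end{gathered}
\end{equation}
The last inequality holds because $\norm{\max_nw_n}^s\le\sum_n\norm{w_n}^s$. If $h$ is a profile, the supremum $M_A(h)$ is attained and has sign $\sigma$, and $\abs{M_A(h)}$ increases with $\abs{h}$.

\begin{lemma}\label{lem:basic}
Let $h,h_1,\dots,h_k$ be profiles, and let $t,A>0$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\abs{t\star h}$ lies between $t\abs{h}$ and $t^{2/p}\abs{h}$.
\item $\abs{M(th)}$ lies between $t\abs{M(h)}$ and $t^{p/2}\abs{M(h)}$. Consequently, $\abs{M_A(h)}$ lies between $\abs{M(h)}$ and $A^{1-p/2}\abs{M(h)}$.
\item Up to an error $O(1)$, $\lo{M(h)}$ lies between $\lo{N(h)}$ and $\frac p2\lo{N(h)}$.
\item $\abs{M(\sum_nh_n)}^{1/p}\le\sum_n\abs{M(h_n)}^{1/p}$.
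\end{enumerate}
\end{lemma}

\begin{proof}
For $t\le1$, monotonicity and \eqref{eq:elastic} give $th\le t\star h\le t^{2/p}h$. Therefore $M(th)\le tM(h)\le M(t^{2/p}h)$. This proves (i) and the first part of (ii) for $t\le1$, and the case $t>1$ follows by inversion. The second part of (ii) follows from $M_A(h)=AM(h/A)$.

By (ii), it suffices to prove (iii) when $\abs{N(h)}=1$. Then $\max_{RB}h$ lies between $\sigma$ and $\sigma R^\sigma$ for every $R>0$, by \eqref{eq:size}. Hence $\abs{M(h)}\approx1$.

If $\sigma=-1$, then $\abs{M(\sum_nh_n)}\le\sum_n\abs{M(h_n)}$ by \eqref{eq:rules}. If $\sigma=1$, choose $\theta_n$ proportional to $M(h_n)^{2/p}$ with $\sum_n\theta_n=1$. By (ii),
\[
M\Big(\sum_nh_n\Big)\le\sum_nM_{\theta_n}(h_n)\le\sum_n\theta_n^{1-p/2}M(h_n)=\Big(\sum_nM(h_n)^{2/p}\Big)^{p/2}.
\]
Both estimates imply (iv).
\end{proof}

\begin{lemma}\label{lem:regular}
Let $h\colon\Pt\to[-\infty,\infty)$ be concave and nondecreasing, with $\sigma h\ge0$ and $0<\abs{M(h)}<\infty$, and suppose that \eqref{eq:elastic} holds. Then $\Rt h$ is a profile. It is bounded and Lipschitz on $RB$, with constants that depend only on $p$, $R$ and an upper bound for $\abs{M(h)}$.

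Consequently, every sequence $(h_n)$ of profiles with $\abs{M(h_n)}\approx1$ has a subsequence along which $\Rt h_n$ converges to a profile, uniformly on compact sets.
\end{lemma}

\begin{proof}
The function $\Rt h$ is concave and nondecreasing. It satisfies \eqref{eq:elastic} because $t^s\le t^\sigma$ for $t\le1$. We have $\Rt h\ge M(h)$ and $h(u)\le(\abs{M(h)}+1)\max\{1,\norm{u}\}$. So, for $v\in RB$, the supremum defining $\Rt h(v)$ may be restricted to a bounded set of weights $w$. The Lipschitz estimate then follows from
\[
\Rt h(v')\ge h(v+w)-\big\lVert w+\abs{v-v'}\big\rVert^s.
\]
If $\sigma=1$, then $\Rt h\ge M(h)>0$. If $\sigma=-1$, then $\Rt h\le0$, and a zero of $\Rt h$ would force $\Rt h(0)=0$, by \eqref{eq:elastic} and continuity. The last assertion follows from the separability of $\Pt$; the same argument shows that the limit does not vanish.
\end{proof}

A sequence $\hh=(h_n)_{n=1}^\infty$ of profiles defines a functional on the finitely supported sequences by
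\[
\norm{a}_{\hh}=\Big\lvert M\Big(\sum_n\abs{a_n}^p\star h_n\Big)\Big\rvert^{1/p}.
\]
By \eqref{eq:rules} and Lemma~\ref{lem:basic}, it is homogeneous, nondecreasing in each $\abs{a_n}$, and subadditive on disjointly supported vectors. In particular, given numbers $\epsilon_n>0$, if we put $\tilde a_n=\max\{\abs{a_n},\epsilon_n\}$ when $a_n\ne0$ and $\tilde a_n=0$ otherwise, then
\begin{equation}\label{eq:tilde}
\norm{a}_{\hh}\le\norm{\tilde a}_{\hh}\le\norm{a}_{\hh}+\sum_n\epsilon_n\abs{M(h_n)}^{1/p}.
\end{equation}
Two sequences of profiles are \emph{equivalent} if their functionals are. A \emph{block sequence} of $\hh$ is a sequence $g_j=\sum_{n\in F_j}t_n\star h_n$, where $t_n>0$ and $F_1<F_2<\cdots$ are nonempty finite sets. Its functional is the restriction of $\norm{\cdot}_{\hh}$ to the span of the block basis $(\sum_{n\in F_j}t_n^{1/p}e_n)_j$.

\section{Subsymmetric sequences in quotients of Lebesgue spaces}\label{sec:subsymmetric}\noindent
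We first show that profiles describe all unconditional sequences.

\begin{proposition}\label{prop:represent}
Let $(x_n)$ be a normalized unconditional basic sequence in a quotient $X$ of $L_p$. There is a sequence $\hh=(h_n)$ of profiles with $\abs{M(h_n)}\approx1$ such that $\norm{\sum_na_nx_n}$ is equivalent to $\norm{a}_{\hh}$.
\end{proposition}

\begin{proof}
Let $Q\colon L_p\to X$ be the quotient map, and set
\[
H_n(v)=\sigma\inf\Big\{\int f^2v^\sigma\colon Qf=x_n\Big\},\qquad v\in\Pt,
\]
with the convention $0/0=0$. The function $H_n$ is nondecreasing and homogeneous of degree $\sigma$, so $\abs{a}^p\star H_n=a^2H_n$ for $a\ne0$. It is also concave. For $\sigma=1$ it is an infimum of linear functions, and for $\sigma=-1$ we use the joint convexity of $(f,v)\mapsto f^2/v$.

Let $a\ne0$ be finitely supported and put $H=\sum_{a_n\ne0}a_n^2H_n$. We claim that
\[
\sup_BH=\sigma I^2,\quad\text{where }
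I=\inf\Big\{\Big\lVert\Big(\sum_na_n^2f_n^2\Big)^{1/2}\Big\rVert_p\colon Qf_n=x_n\Big\}.
\]
For $\sigma=1$, this follows from $\max_{v\in B}\int S^2v=\norm{S}_p^2$ and the minimax theorem \cite{Sion}. Indeed, $\int\sum_na_n^2f_n^2v$ is convex and continuous in $(f_n)$, and it is linear and weakly continuous in $v$. For $\sigma=-1$, the claim follows from $\inf_{v\in B}\int S^2/v=\norm{S}_p^2$ by exchanging two infima.

By homogeneity, $M_A(H)=\sigma c(p,A)I^p$ for some $c(p,A)>0$. In particular $\abs{M(H_n)}\approx1$, so $h_n=\Rt H_n$ is a profile with $\abs{M(h_n)}\approx1$. By \eqref{eq:rules},
\[
H\le\sum_n\abs{a_n}^p\star h_n\le\Rt H,
\]
whence $\norm{a}_{\hh}\approx I$. Lemma~\ref{lem:lifting} and unconditionality finish the proof.
\end{proof}

Let $E_j$ be the conditional expectation with respect to the dyadic intervals of length $2^{-j}$. For $u\in\Pt$ put $u_m^*=\max_{0\le j\le m}E_ju$ and $u^*=\sup_mu_m^*$. Doob's inequality states that $\norm{u^*}\le s'\norm{u}$.

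\begin{lemma}\label{lem:maximal}
Let $h$ be a profile and $R,\epsilon>0$. For all large $m$ we have $h(u)\le h(u_m^*)+\epsilon$ for every $u\in RB$.
\end{lemma}

\begin{proof}
Otherwise there are $m_k\to\infty$ and $u_k\in RB$ with $h(u_k)>h((u_k)^*_{m_k})+\epsilon$. We may assume that $u_k\to u$ weakly. For each $j$ we have $E_ju_k\to E_ju$ in norm, so
\[
h(u)\ge\limsup_kh(u_k)\ge\lim_kh(E_ju_k)+\epsilon=h(E_ju)+\epsilon.
\]
Letting $j\to\infty$ contradicts the continuity of $h$.
\end{proof}

\begin{proposition}\label{prop:decoupling}
For each $n$, let $(h_{n,j})_{j=1}^\infty$ be a sequence of profiles such that $\Rt h_{n,j}$ converges pointwise to a profile $\psi_n$. One can choose $j_1,j_2,\dots$ recursively, each of them as large as we wish, so that $\hh=(h_{n,j_n})_n$ is equivalent to $\bpsi=(\psi_n)_n$ with a constant that depends only on $p$.
\end{proposition}

\begin{proof}
Applying a suitable operation $t\star{}$ for each $n$, we may assume that $\abs{\psi_n(0)}=1$. Then $\abs{M(h_{n,j})}\to1$. Also $\psi_n(0)\le M(\psi_n)\le\liminf_jM(\Rt h_{n,j})$, so $\abs{M(\psi_n)}\approx1$. Let $R$ be large and $\epsilon$ small, both depending only on $p$. Put $\epsilon_n=2^{-n}\epsilon$ and $R_n=R\epsilon_n^{-p/s}$.

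Set $m_0=0$. At step $n$ we make three choices. First, we choose $l_n\ge m_{n-1}$ as in Lemma~\ref{lem:maximal} for $\psi_n$, $R_n$ and $\epsilon_n$. Next, we choose $j_n$ so large that $h_n=h_{n,j_n}$ satisfies $\abs{M(h_n)}\approx1$, and $\abs{\Rt h_n-\psi_n}\le\epsilon_n$ on the relatively compact set $\{u^*_{l_n}\colon u\in R_nB\}$. Finally, we choose $m_n\ge l_n$ as in Lemma~\ref{lem:maximal} for $h_n$, $R_n$ and $\epsilon_n$. For $u\in R_nB$ we get
\begin{align*}
h_n(u)&\le\Rt h_n(u^*_{l_n})+\norm{u^*_{m_n}-u^*_{l_n}}^s+\epsilon_n
\le\psi_n(u^*)+\norm{u^*_{m_n}-u^*_{l_n}}^s+2\epsilon_n,\\
\psi_n(u)&\le\psi_n(u^*_{l_n})+\epsilon_n\le\Rt h_n(u^*)+2\epsilon_n.
\end{align*}

Let $a$ satisfy $\max\{\norm{a}_{\hh},\norm{a}_{\bpsi}\}=1$, and let $\tilde a$ be as in \eqref{eq:tilde}. Put
\[
t_n=\tilde a_n^p,\qquad H=\sum_nt_n\star h_n,\qquad \Psi=\sum_nt_n\star\psi_n.
\]
Then $\abs{M(H)},\abs{M(\Psi)}\le C$, and every nonzero $t_n$ lies in $[\epsilon_n^p,C]$. Given $u\in RB$, apply the two inequalities above to $t_n^{-1/s}u$, multiply by $t_n$ and add. Since $\sum_n(u^*_{m_n}-u^*_{l_n})^s\le(u^*)^s$, we obtain from \eqref{eq:rules} that
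\[
H(u)\le\Psi(u^*)+\norm{u^*}^s+C\epsilon,\qquad\Psi(u)\le\Rt H(u^*)+C\epsilon.
\]
Let $A=2(s')^s$. A weight $u$ at which $M_A(H)$ is attained satisfies $\norm{u}^s\le M(H)-M_A(H)\le C$, and likewise for $\Psi$. We fix $R$ so that these weights belong to $RB$. By Doob's inequality,
\[
M_A(H)\le M(\Psi)+C\epsilon,\qquad M_A(\Psi)\le M(\Rt H)+C\epsilon.
\]
Whatever the sign $\sigma$, Lemma~\ref{lem:basic}(ii) now gives
\[
\abs{M(H)}\le C(\abs{M(\Psi)}+\epsilon),\qquad\abs{M(\Psi)}\le C(\abs{M(H)}+\epsilon).
\]
One of $\abs{M(H)}$ and $\abs{M(\Psi)}$ is at least $1$. So, if $\epsilon$ is small, both are bounded away from zero. By \eqref{eq:tilde}, so are $\norm{a}_{\hh}$ and $\norm{a}_{\bpsi}$.
\end{proof}

\begin{theorem}\label{thm:symmetric}
Every normalized weakly null sequence in an $\SQ_p$-space has a symmetric basic subsequence $(x_n)$. More precisely, there is a profile $\psi$ such that $\norm{\sum_na_nx_n}$ is equivalent to
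\[
\Big\lvert M\Big(\sum_n\abs{a_n}^p\star\psi\Big)\Big\rvert^{1/p}.
\]
\end{theorem}

\begin{proof}
We may work in a quotient of $L_p$. By Theorem~\ref{thm:Odell} and Proposition~\ref{prop:represent}, a subsequence is described by a sequence $(h_j)$ of profiles with $\abs{M(h_j)}\approx1$. By Lemma~\ref{lem:regular}, we may assume that $\Rt h_j$ converges to a profile $\psi$. Apply Proposition~\ref{prop:decoupling} with $h_{n,j}=h_j$.
\end{proof}

A subsymmetric basic sequence in a reflexive space is semi-normalized and weakly null. Hence every subsymmetric basic sequence in an $\SQ_p$-space is symmetric, and has the form just described.

\section{Compactness of optimal weights}\label{sec:compactness}\noindent
A profile $h$ is \emph{normalized} if $\abs{N(h)}=1$, and the \emph{normalization} of a profile $h$ is $h/\abs{N(h)}$. If $h$ is normalized, the function
\[
F_h(v)=h(v)-\tfrac12\norm{v}^s
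\]
is strictly concave and weakly upper semicontinuous. So it has a unique maximizer $\pi(h)$ on $B$, which we call the \emph{optimal weight} of $h$. Since $h(\pi(h))\ge N(h)-1/2$,
\begin{equation}\label{eq:optimal}
\tfrac12\le\abs{h(\pi(h))}\le\tfrac32.
\end{equation}
Given a set $A$ of normalized profiles and $c\in(0,\infty)^k$, we denote by $\Sigma_c(A)$ the set of normalizations of the profiles $\sum_{i=1}^kc_ih_i$ with $h_1,\dots,h_k\in A$.

The aim of this section is Theorem~\ref{thm:compactness}, which produces norm convergent sequences of optimal weights. For $\tau>0$, put
\[
h^{[\tau]}(v)=\max_{w\in\tau B}h(v+w).
\]

\begin{lemma}\label{lem:perturb}
Let $h,h_1,\dots,h_k$ be profiles and $\tau>0$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $h^{[\tau]}$ is a profile, and $h^{[\tau]}(v)$ is concave and nondecreasing in $\tau$. The function $\lo{h^{[\tau]}(v)}$ is $1$-Lipschitz in $\log\tau$ and $(1/\tau)$-Lipschitz in $v$.
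\item If $\sum_i\tau_i^s\le\tau^s$, then $\sum_ih_i^{[\tau_i]}\le(\sum_ih_i)^{[\tau]}$.
\item For $v\in B$ there are $w\in\tau B$ and $v'\in B$ such that $v'\le v+w$, $\norm{v'-v}\le2\tau$ and $\lo{h^{[\tau]}(v)}\le\lo{h(v')}+\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Concavity, monotonicity and \eqref{eq:elastic} are inherited from $h$. For $t\le1$ we have $h(v+tw)\ge t^\sigma h(v+w)$, which gives the estimate in $\log\tau$. The estimate in $v$ then follows from $h^{[\tau]}(v)\le h^{[\tau+\norm{v-v'}]}(v')$. For (ii), take the pointwise maximum of the maximizers. For (iii), take a maximizer $w$ and put $v'=(v+w)/(1+\tau)$.
\end{proof}

\begin{definition}
Let $(h_\lambda)_{\lambda\in\Lambda}$ be a family of profiles, $\Ut$ an ultrafilter on $\Lambda$, and $\delta>0$. A profile $h$ is a \emph{$\delta$-limit} of $(h_\lambda)$ along $\Ut$ if the following conditions hold.
\begin{enumerate}[leftmargin=2.5em]
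\item[(L)] $\lo{h(v)}\le\lim_{\Ut}\lo{h_\lambda^{[\delta]}(v)}+\delta$ for every $v\in B$.
\item[(U)] $\lim_{\Ut}\lo{h_\lambda(u_\lambda)}\le\lo{h^{[\delta]}(u)}+\delta$ whenever $u_\lambda\in B$ and $u$ is the weak limit of $(u_\lambda)$ along $\Ut$.
\end{enumerate}
For a set $A$ of normalized profiles, $[A]_\delta$ is the set of normalized profiles that are $\delta$-limits of some family in $A$.
\end{definition}

The set $[A]_\delta$ increases with $A$ and with $\delta$. It contains $A$, by weak upper semicontinuity. Applying (L) and (U) to the weights $v'$ of Lemma~\ref{lem:perturb}(iii), we get, for every $\tau>0$,
\begin{equation}\label{eq:LU}
\begin{aligned}
\lo{h^{[\tau]}(v)}&\le\lim_{\Ut}\lo{h_\lambda^{[\tau+\delta]}(v)}+\tau+\delta,\\
\lim_{\Ut}\lo{h_\lambda^{[\tau]}(u_\lambda)}&\le\lo{h^{[\tau+\delta]}(u)}+\tau+\delta.
\end{aligned}
\end{equation}
Products of ultrafilters are always taken so that their limits are the iterated limits $\lim_{\lambda_1}\cdots\lim_{\lambda_k}$.

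\begin{lemma}\label{lem:closure}
Let $A$ be a set of normalized profiles, $\delta,\delta'>0$ and $c\in(0,\infty)^k$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $h$ is a $\delta$-limit of $(h_\lambda)$, then the normalization of $h$ is a $3\delta$-limit of the normalizations of the profiles $h_\lambda$.
\item $[[A]_{\delta'}]_\delta\subseteq[A]_{2(\delta+\delta')}$.
\item $\Sigma_c([A]_\delta)\subseteq[\Sigma_c(A)]_{3k\delta}$.
\item If $\delta\le1$ and $h\in[A]_\delta$, there is $h'\in A$ with $\norm{\pi(h')-\pi(h)}\le\omega(\delta)$. Here $\omega$ depends only on $p$, and $\omega(\delta)\to0$ as $\delta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (L), (U) and Lemma~\ref{lem:perturb}(iii), the numbers $\lo{N(h)}$ and $\lim\lo{N(h_\lambda)}$ differ by at most $2\delta$. This gives (i). For (ii), use the ultrafilter defined by the iterated limit and apply \eqref{eq:LU}.

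To prove (iii), let $h_i$ be a $\delta$-limit of $(h_{i,\lambda})$ along $\Ut_i$, for $i=1,\dots,k$. By (i), it suffices to show that $\sum_ic_ih_i$ is a $k\delta$-limit of $\sum_ic_ih_{i,\lambda_i}$ along the product ultrafilter. Condition (L) follows from Lemma~\ref{lem:perturb}(ii). Now let $u=u(\lambda_1,\dots,\lambda_k)\in B$ have weak limit $u^0$. We use the weak upper semicontinuity of $h_{i,\lambda_i}$ for the limits in $\lambda_{i+1},\dots,\lambda_k$, then (U) for the limit in $\lambda_i$, and then the weak upper semicontinuity of $h_i^{[\delta]}$ for the remaining limits. This gives
\[
\lim\lo{h_{i,\lambda_i}(u)}\le\lo{h_i^{[\delta]}(u^0)}+\delta.
\]
Adding over $i$ and using Lemma~\ref{lem:perturb}(ii) again, we obtain (U).

To prove (iv), let $h$ be a $\delta$-limit of a family $(h_\lambda)$ in $A$. By (L) at $\pi(h)$, Lemma~\ref{lem:perturb}(iii) and \eqref{eq:optimal}, there are $v_\lambda\in B$ with
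\[
\norm{v_\lambda-\pi(h)}\le2\delta,\qquad\lim F_{h_\lambda}(v_\lambda)\ge\max_BF_h-C\delta.
\]
In the same way, (U) with $u_\lambda=\pi(h_\lambda)$ and the weak lower semicontinuity of the norm give $\lim F_{h_\lambda}(u_\lambda)\le\max_BF_h+C\delta$. So $F_{h_\lambda}(v_\lambda)\ge F_{h_\lambda}(u_\lambda)-C\delta$ for some $\lambda$. Since $h_\lambda$ is concave and $u_\lambda$ maximizes $F_{h_\lambda}$,
\[
\frac{\norm{u_\lambda}^s+\norm{v_\lambda}^s}{2}-\Big\lVert\frac{u_\lambda+v_\lambda}{2}\Big\rVert^s\le C\delta.
\]
The function $\norm{\cdot}^s$ is uniformly convex on $B$, so we may take $h'=h_\lambda$.
\end{proof}

In the next two lemmas, $(h_\lambda)_{\lambda\in\Lambda}$ is a family of normalized profiles, $\Ut$ is an ultrafilter on $\Lambda$, and
\begin{equation}\label{eq:gamma}
\gamma_\tau(v)=\lim_{\Ut}h_\lambda^{[\tau]}(v),\qquad\tau>0,\ v\in\Pt.
\end{equation}
By \eqref{eq:size} and Lemma~\ref{lem:perturb}(i), $\gamma_\tau$ is a profile, and $\gamma_\tau(v)$ is concave and nondecreasing in $\tau$.

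\begin{lemma}\label{lem:budget}
For $0<\eta\le1$ there is a constant $K_\eta$, depending only on $p$ and $\eta$, with the following property. If $u\colon\Lambda^k\to B$ has weak limit $u^0$ along $\Ut^k$, and $\emptyset\ne I\subseteq\{1,\dots,k\}$, then
\[
\lim_{\Ut^k}\frac1{\abs{I}}\sum_{i\in I}h_{\lambda_i}(u)\le\gamma_\tau\big((1+\eta)u^0\big),
\qquad\text{where }\tau=\Big(\frac{K_\eta}{\abs{I}}\Big)^{1/s}.
\]
\end{lemma}

\begin{proof}
By homogeneity and the strict convexity of $x^s$, there is a constant $K$ such that
\[
\big(y-(1+\eta)x\big)_+^s\le K\big(y^s-x^s-sx^{s-1}(y-x)\big),\qquad x,y\ge0.
\]
Let $u^i=u^i(\lambda_1,\dots,\lambda_i)$ be the iterated weak limit of $u$ in the last $k-i$ variables, and set $w_i=(u^i-(1+\eta)u^{i-1})_+$. Since $u^i-u^{i-1}$ tends weakly to zero in the variable $\lambda_i$,
\[
\lim_{\Ut^k}\norm{w_i}^s\le K\Big(\lim_{\Ut^k}\norm{u^i}^s-\lim_{\Ut^k}\norm{u^{i-1}}^s\Big).
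\]
The right sides telescope. So we can choose $\tau_i>\lim\norm{w_i}$ with $\sum_i\tau_i^s\le K_\eta:=K+1$. Using weak upper semicontinuity twice, we get
\[
\lim_{\Ut^k}h_{\lambda_i}(u)\le\lim_{\Ut^k}h_{\lambda_i}(u^i)
\le\lim_{\Ut^k}h_{\lambda_i}^{[\tau_i]}\big((1+\eta)u^{i-1}\big)
\le\gamma_{\tau_i}\big((1+\eta)u^0\big).
\]
The mean of the numbers $\tau_i$, $i\in I$, is at most $\tau$. We conclude by concavity in $\tau$.
\end{proof}

The following lemma is our law of large numbers.

\begin{lemma}\label{lem:LLN}
Suppose that $\lo{N(\gamma_\tau)}\ge-o(\log(1/\tau))$ as $\tau\to0$. For every $0<\delta<1$ there are $k\in\NN$ and $c\in(0,\infty)^k$ such that the family $\sum_{i=1}^kc_ih_{\lambda_i}$ has a $\delta$-limit along $\Ut^k$.
\end{lemma}

\begin{proof}
Put $\eta=\delta/2$, and choose integers $L\ge6/(\eta\delta)$ and $D\ge\max\{2,LK_\eta/\delta^s\}$. Set
\[
\theta_j=(K_\eta/D^j)^{1/s},\qquad\nu_j=\lo{N(\gamma_{\theta_j})}.
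\]
The sequence $(\nu_j)$ is nonincreasing and $\nu_j\ge-o(j)$. So there is $n$ with $\nu_n\le\nu_{n+L}+1$. For a suitable $k$, split $\{1,\dots,k\}$ into sets $I_j$ with $\abs{I_j}=D^j$, $n\le j<n+L$. We claim that
\[
g=\sum_{j=n+1}^{n+L}\gamma_{\theta_j}
\quad\text{is a $\delta$-limit of}\quad
G_\lambda=\sum_{j=n}^{n+L-1}D^{-j}\sum_{i\in I_j}h_{\lambda_i}.
\]
Since $\sum_jD^j\theta_{j+1}^s=LK_\eta/D\le\delta^s$, Lemma~\ref{lem:perturb}(ii) gives $\lim G_\lambda^{[\delta]}\ge g$. This proves (L).

Let $u\colon\Lambda^k\to B$ have weak limit $u^0$. Choose $\bar v\in B$ at which $N(\gamma_{\theta_{n+L}})$ is attained, and put $v=(1+\eta)u^0+\eta\bar v$. By Lemma~\ref{lem:budget},
\[
\lim G_\lambda(u)\le\sum_{j=n}^{n+L-1}\gamma_{\theta_j}(v).
\]
By \eqref{eq:size}, for $n\le j\le n+L$ we have
\[
\nu_{n+L}+\log\eta\le\lo{\gamma_{\theta_j}(v)}\le\nu_n+\log2.
\]
Hence these $L+1$ numbers $\abs{\gamma_{\theta_j}(v)}$ are within a factor $6/\eta$ of each other. The sum of the first $L$ and the sum of the last $L$ are therefore within a factor $1+6/(\eta L)\le e^\delta$ of each other. Since $v-u^0\in\delta B$,
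\[
\lim\lo{G_\lambda(u)}\le\lo{g(v)}+\delta\le\lo{g^{[\delta]}(u^0)}+\delta.
\]
This proves (U).
\end{proof}

\begin{theorem}\label{thm:compactness}
Let $\Gt_1\supseteq\Gt_2\supseteq\cdots$ be nonempty sets of normalized profiles with the following properties.
\begin{enumerate}[label=(G.\arabic*),leftmargin=*]
\item\label{G1} For all $m,k\in\NN$ and $c\in(0,\infty)^k$ there is $m'$ with $\Sigma_c(\Gt_{m'})\subseteq\Gt_m$.
\item\label{G2} For every sequence $(g_m)$ with $g_m\in\Gt_m$, there are an infinite set $J\subseteq\NN$ and numbers $\beta_k=o(\log k)$ such that
\[
\Big\langle N\Big(\frac1k\sum_{l=1}^kg_{m_l}\Big)\Big\rangle\ge-\beta_k
\]
whenever $m_1<\dots<m_k$ belong to $J$ and $m_1$ is large enough in terms of $k$.
\end{enumerate}
Then there are $g_m\in\Gt_m$ such that $(\pi(g_m))$ converges in norm.
\end{theorem}

\begin{proof}
Call a proper filter $\Ff$ on the set of normalized profiles \emph{admissible} if every $A\in\Ff$ satisfies two conditions:
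\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $[A']_\delta\subseteq A$ for some $A'\in\Ff$ and some $\delta>0$;
\item for all $k$ and $c\in(0,\infty)^k$ there is $A'\in\Ff$ with $\Sigma_c(A')\subseteq A$.
\end{enumerate}
By \ref{G1} and Lemma~\ref{lem:closure}, the sets $[\Gt_m]_{1/m}$ generate an admissible filter. By Zorn's lemma, it is contained in a maximal admissible filter $\Ff$. Let $\Ut$ be an ultrafilter containing $\Ff$. Define $\gamma_\tau$ by \eqref{eq:gamma}, with the normalized profiles indexed by themselves.

\emph{Step 1: the hypothesis of Lemma~\ref{lem:LLN} holds.} Consider finitely many pairs $(v,\tau)\in B\times[1/m,1]$. There is $h\in[\Gt_m]_{1/m}$ such that $\lo{h^{[2\tau]}(v)}\le\lo{\gamma_{2\tau}(v)}+1$ for all of them. By the second inequality in \eqref{eq:LU}, there is $g_m\in\Gt_m$ such that $\lo{g_m^{[\tau]}(v)}\le\lo{\gamma_{2\tau}(v)}+4$ for all of them. Exhausting a countable dense set of pairs and using Lemma~\ref{lem:perturb}(i), we obtain $g_m\in\Gt_m$ with
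\[
\limsup_m\lo{g_m^{[\tau]}(v)}\le\lo{\gamma_{2\tau}(v)}+4,\qquad v\in B,\ 0<\tau\le1.
\]
Let $J$ and $\beta_k$ be given by \ref{G2}. Apply Lemma~\ref{lem:budget} to the family $(g_m)_{m\in J}$ and a free ultrafilter on $J$. We take $\eta=1$ and $I=\{1,\dots,k\}$, and we let $u$ be a maximizer of $\sum_lg_{m_l}$ on $B$. With $\tau=(K_1/k)^{1/s}$ and $k$ large, we get
\[
-\beta_k\le\lo{N(\gamma_{2\tau})}+4+\log2.
\]
Since $N(\gamma_\tau)$ is monotone in $\tau$, this is what we need.

\emph{Step 2: the sets $\Dt_\delta=\bigcap_{A\in\Ff}[A]_\delta$ belong to $\Ff$.} Let $0<\delta<1$, and let $c$ and a $\delta$-limit $g$ be given by Lemma~\ref{lem:LLN}. Given $A\in\Ff$, choose $A'\in\Ff\subseteq\Ut$ with $\Sigma_c(A')\subseteq A$. By Lemma~\ref{lem:closure}(i), the normalization of $g$ belongs to $[A]_{3\delta}$. Thus all the sets $\Dt_\delta$ are nonempty. By Lemma~\ref{lem:closure} and condition (b),
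\[
[\Dt_{\delta'}]_\delta\subseteq\Dt_{2(\delta+\delta')},\qquad
\Sigma_c(\Dt_\delta)\subseteq\Dt_{3k\delta}\quad\text{for all }c\in(0,\infty)^k.
\]
So these sets generate an admissible filter. It contains $\Ff$ by condition (a), and hence equals $\Ff$ by maximality.

\emph{Step 3: a point of continuity.} Let $Z$ be the intersection of the weak closures of the sets $\pi(A)$, $A\in\Ff$. It is a nonempty weakly compact subset of $B$. Let $h\in\Dt_\delta$ with $\delta\le1$. By Lemma~\ref{lem:closure}(iv), the closed ball of center $\pi(h)$ and radius $\omega(\delta)$ meets $\pi(A)$ for every $A\in\Ff$. By weak compactness, it meets $Z$.

The norm is lower semicontinuous on the compact metrizable space $(Z,\text{weak})$. By Baire's theorem, it has a point of continuity $v_*\in Z$. By uniform convexity, every sequence in $Z$ that converges weakly to $v_*$ converges in norm.

By Step 2, there are $h_m\in\Dt_{1/m}$ such that $\pi(h_m)\to v_*$ weakly. Choose $z_m\in Z$ with $\norm{z_m-\pi(h_m)}\le\omega(1/m)$. Then $z_m\to v_*$ weakly, hence in norm. So $\pi(h_m)\to v_*$ in norm. Finally,
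\[
h_m\in[[\Gt_m]_{1/m}]_{1/m}\subseteq[\Gt_m]_{4/m},
\]
and Lemma~\ref{lem:closure}(iv) yields $g_m\in\Gt_m$ with $\pi(g_m)\to v_*$.
\end{proof}

\section{Copies of $\ell_r$ in quotients of Lebesgue spaces}\label{sec:lr}\noindent
Fix a sequence $\hh$ of profiles. Let $\Tt$ be the set of pointwise limits of sequences $(\Rt b_j)$, where $(b_j)$ is a block sequence of $\hh$ with $\abs{M(b_j)}=1$. It is a nonempty set of profiles by Lemma~\ref{lem:regular}. As in the proof of Proposition~\ref{prop:decoupling}, $\abs{M(\psi)}\approx1$ for $\psi\in\Tt$. Let $\Ht$ be the set of all nonempty finite sums
\[
\sum_ic_i\,(t_i\star\psi_i),\qquad c_i\ge1,\ t_i>0,\ \psi_i\in\Tt.
\]

\begin{lemma}\label{lem:realize}
Every sequence $(g_m)$ in $\Ht$ is equivalent to a block sequence of $\hh$. If $\abs{M(g_m)}\approx1$, then it has a subsequence equivalent to a constant sequence $(\psi,\psi,\dots)$ with $\psi\in\Tt$. The constants depend only on $p$.
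\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(ii), we may replace the coefficients $c_i$ by their integer parts. Then $(g_m)$ is a block sequence of a sequence $(\psi_n)$ in $\Tt$. By Proposition~\ref{prop:decoupling}, $(\psi_n)$ is equivalent to a block sequence of $\hh$. Hence $(g_m)$ is equivalent to a block sequence $(b_m)$ of $\hh$. If $\abs{M(g_m)}\approx1$, we may rescale so that $\abs{M(b_m)}=1$. Pass to a subsequence along which $\Rt b_m$ converges, and apply Proposition~\ref{prop:decoupling} once more.
\end{proof}

We now single out the exponent. For $j=0,1,2,\dots$, set
\[
\phi(j)=\inf_{\psi\in\Tt}\lo{M(e^j\psi)}.
\]
Let $g\in\Ht$. Apply Lemma~\ref{lem:realize} to the constant sequence with term $\abs{M(g)}^{-1}\star g$. We get $\psi\in\Tt$ with $\abs{M(kg)}\approx\abs{M(g)}\,\abs{M(k\psi)}$ for all $k\in\NN$. Consequently,
\begin{equation}\label{eq:super}
\lo{M(e^jg)}\ge\lo{M(g)}+\phi(j)-C,\qquad g\in\Ht.
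\end{equation}
In particular, $\phi(i+j)\ge\phi(i)+\phi(j)-C$. By Fekete's lemma and Lemma~\ref{lem:basic}(ii), there is a number $\alpha$ between $1$ and $p/2$ such that
\begin{equation}\label{eq:alpha}
\phi(j)=\sigma\alpha j+o(j).
\end{equation}

For a profile $g$ and an integer $i\ge0$, put
\[
g^{(i)}=e^i\,(e^{-\alpha i}\star g).
\]
Let $\Gt_m$ be the set of normalized profiles $g\in m\Ht$ for which there is a weight $w$, called a \emph{witness}, such that $\norm{w}\le1/m$ and
\begin{equation}\label{eq:homog}
\big\lvert\lo{g^{(i)}(u)}-\lo{g(u)}\big\rvert\le\frac1m
\qquad\text{whenever }0\le i\le m\text{ and }w\le u\in mB.
\end{equation}
These sets decrease with $m$.

\begin{lemma}\label{lem:nonempty}
The set $\Gt_m$ is nonempty for every $m$.
\end{lemma}

\begin{proof}
Put $\eta=1/(2m^2)$, and let $n>m$ be large. The terms $o(\cdot)$ below refer to $n\to\infty$ with $m$ fixed, and they are uniform in the other variables. Choose $\psi\in\Tt$ with $\lo{M(e^{4n}\psi)}\le\phi(4n)+1$. By \eqref{eq:super},
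\[
\phi(j)\le\lo{M(e^j\psi)}\le\phi(4n)-\phi(4n-j)+C,\qquad0\le j\le4n.
\]
By \eqref{eq:alpha}, $\lo{M(\psi^{(j)})}=o(n)$ for these $j$. Hence $\lo{N(\psi^{(j)})}=o(n)$ too. Set
\[
g=\sum_{j=n}^{3n}e^{-\eta\abs{j-2n}}\psi^{(j)},
\quad\text{so that}\quad
g^{(i)}=\sum_{j=n+i}^{3n+i}e^{-\eta\abs{j-i-2n}}\psi^{(j)}.
\]
Let $J$ consist of $2n$ and of the integers in $[n,n+m)\cup(3n,3n+m]$. Choose $v_j\in B$ at which $N(\psi^{(j)})$ is attained, and put $w=(m\abs{J})^{-1}\sum_{j\in J}v_j$.

Let $w\le u\in mB$ and $0\le i\le m$. By \eqref{eq:size}, $\abs{\psi^{(j)}(u)}=e^{o(n)}$ for $j\in J$. In the expression for $g^{(i)}$, the coefficient of $\psi^{(2n)}$ is at least $e^{-\eta m}$, while the coefficients with index outside $[n+m,3n]$ are at most $e^{-\eta(n-m)}$. So the latter terms contribute a fraction $o(1)$ of $g^{(i)}(u)$. On $[n+m,3n]$, the coefficients of $g$ and $g^{(i)}$ agree up to a factor $e^{\eta m}=e^{1/(2m)}$. This proves \eqref{eq:homog} for large $n$.

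By Lemma~\ref{lem:basic}, $\abs{N(g)}\le e^{o(n)}$. So, in the normalization of $g$, the coefficient of each $e^{-\alpha j}\star\psi$ is at least $e^{n/2-o(n)}\ge m$. Therefore the normalization of $g$ belongs to $\Gt_m$.
\end{proof}

\begin{lemma}\label{lem:hypotheses}
The sets $\Gt_m$ satisfy \ref{G1} and \ref{G2}.
\end{lemma}

\begin{proof}
Let $c\in(0,\infty)^k$ and $g_1,\dots,g_k\in\Gt_{m'}$. By Lemma~\ref{lem:basic}, $\abs{N(\sum_lc_lg_l)}$ is bounded in terms of $c$ and $p$. So the normalization of $\sum_lc_lg_l$ belongs to $m\Ht$ if $m'$ is large. If also $m'\ge km$, the sum of the witnesses of the $g_l$ is a witness for it. This proves \ref{G1}.

Now let $g_m\in\Gt_m$ for all $m$. By Lemma~\ref{lem:realize}, some subsequence $(g_m)_{m\in J}$ is equivalent to a constant sequence in $\Tt$. Let $k\ge2$ and $i=\lceil\log k\rceil$, and let $m_1<\dots<m_k$ be elements of $J$ with $m_1\ge k$. Then $\lo{M(\sum_lg_{m_l})}\ge\phi(i)-C$. By \eqref{eq:alpha}, the profile
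\[
G=e^{-\alpha i}\star\sum_lg_{m_l}=e^{-i}\sum_lg_{m_l}^{(i)}
\]
satisfies $\lo{M(G)}\ge-o(i)$, and hence $\lo{N(G)}\ge-o(i)$. Let $u\in2B$ be the sum of a maximizer of $G$ on $B$ and of the witnesses of the profiles $g_{m_l}$. By \eqref{eq:size} and \eqref{eq:homog},
\[
\Big\langle N\Big(\frac1k\sum_lg_{m_l}\Big)\Big\rangle\ge\lo{G(u)}-C\ge\lo{N(G)}-C\ge-o(\log k).
\]
This proves \ref{G2}.
\end{proof}

\begin{proposition}\label{prop:lr}
Let $r=p/\alpha$. Then $\hh$ has a block sequence whose functional is equivalent to the norm of $\ell_r$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:compactness}, there are $v_*\in B$, integers $m_j\ge2^{j+1}$ growing as fast as we wish, and profiles $g_j\in\Gt_{m_j}$ such that $\sum_j\norm{\pi(g_j)-v_*}\le1$. Let $w_j$ be a witness for $g_j$, and put
\[
v_0=v_*+\sum_j\big(\abs{\pi(g_j)-v_*}+w_j\big)\in3B.
\]
Let $v_0\le u\in4B$. Since $u\ge\pi(g_j)$, it follows from \eqref{eq:size} and \eqref{eq:optimal} that $\abs{g_j(u)}\approx1$. By \eqref{eq:homog} and Lemma~\ref{lem:basic}(i),
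\begin{equation}\label{eq:power}
\abs{(t\star g_j)(u)}\approx t^{1/\alpha},\qquad e^{-\alpha m_j}\le t\le1.
\end{equation}

Let $a$ be finitely supported with $\norm{a}_r=1$, and define $\tilde a$ as in \eqref{eq:tilde}, with $\epsilon_j=e^{-m_j/r}$. Put $G=\sum_j\tilde a_j^p\star g_j$. By \eqref{eq:power},
\[
\abs{G(u)}\approx\sum_j\tilde a_j^r\approx1\qquad\text{for }v_0\le u\in4B.
\]
Since $G(v_0/3)\le N(G)\le\sup_{v\in B}G(v+v_0)$, we get $\abs{N(G)}\approx1$. Hence $\norm{\tilde a}_{\gb}\approx1$, where $\gb=(g_j)$. If the integers $m_j$ are large enough, \eqref{eq:tilde} gives $\norm{a}_{\gb}\approx1$. Finally, $\gb$ is a sequence in $\Ht$, so it is equivalent to a block sequence of $\hh$ by Lemma~\ref{lem:realize}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $1<p<\infty$. Every infinite-dimensional subspace of a quotient of an $L_p$-space contains a subspace isomorphic to $\ell_r$ for some $r$ with $\min\{p,2\}\le r\le\max\{p,2\}$.
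\end{theorem}

\begin{proof}
We may assume that $p\ne2$ and that the space is a subspace of a quotient of $L_p$. Being reflexive, it contains a normalized weakly null sequence. By Theorem~\ref{thm:Odell} and Proposition~\ref{prop:represent}, a subsequence is described by a sequence $\hh$ of profiles. By Proposition~\ref{prop:lr}, it has a block basis equivalent to the unit vector basis of $\ell_r$. Since $\alpha$ lies between $1$ and $p/2$, the exponent $r=p/\alpha$ lies between $p$ and $2$.
\end{proof}

For the next two corollaries we use three classical theorems.
\begin{itemize}[leftmargin=*]
\item A reflexive subspace of an $L_1$-space embeds into an $L_q$-space for some $1<q\le2$ (Rosenthal \cite{Rosenthal}).
\item A nonreflexive subspace of $L_1$ contains a complemented copy of $\ell_1$ (Kadec and Pe{\l}czy\'nski \cite{KP}).
\item An operator on a $C(K)$-space that is not weakly compact is an isomorphism on some copy of $c_0$ (Pe{\l}czy\'nski \cite{Pel}).
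\end{itemize}

\begin{corollary}\label{cor:quotient}
Every infinite-dimensional $\SQ_p$-space, $1<p<\infty$, has a quotient isomorphic to $\ell_r$ for some $r$ between $p$ and $2$. Every infinite-dimensional subspace of $L_1$ has a quotient isomorphic to $\ell_r$ for some $1\le r\le2$.
\end{corollary}

\begin{proof}
For the first assertion, apply Theorem~\ref{thm:main} to the dual space and use reflexivity. A reflexive subspace of $L_1$ is an $\SQ_q$-space for some $1<q\le2$, and a nonreflexive one has $\ell_1$ as a quotient.
\end{proof}

\begin{corollary}
Let $K$ be a compact Hausdorff space. Every infinite-dimensional quotient of $C(K)$ contains a copy of $c_0$ or of $\ell_r$ for some $2\le r<\infty$.
\end{corollary}

\begin{proof}
If the quotient $X$ does not contain $c_0$, then the quotient map is weakly compact, so $X$ is reflexive. Its dual is a reflexive subspace of the $L_1$-space $C(K)^*$. Hence $X$ is an $\SQ_p$-space for some $2\le p<\infty$, and Theorem~\ref{thm:main} applies.
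\end{proof}

\begin{corollary}\label{cor:variable}
Let $P$ be a variable exponent such that $1<P^-\le P^+\le2$ or $2\le P^-\le P^+<\infty$. Let $X$ be an infinite-dimensional subspace of a quotient of $L_P$. Then every normalized weakly null sequence in $X$ has a symmetric subsequence, $X$ contains some $\ell_r$, and $X$ has a quotient isomorphic to some $\ell_q$.
\end{corollary}

\begin{proof}
Combine Lemma~\ref{lem:variable} with Theorem~\ref{thm:symmetric}, Theorem~\ref{thm:main} and Corollary~\ref{cor:quotient}.
\end{proof}

Our argument uses the fact that all the profiles involved have the same sign. We do not know whether Corollary~\ref{cor:variable} remains true when $1<P^-<2<P^+<\infty$.

\begin{thebibliography}{99}
\bibitem{Aldous} D. J. Aldous, \emph{Subspaces of $L^1$, via random measures}, Trans. Amer. Math. Soc. \textbf{267} (1981), 445--463.
\bibitem{AB} J. L. Ansorena and G. Bello, \emph{On the basic sequence structure of variable exponent Lebesgue spaces}, arXiv:2512.19538 (2025).
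\bibitem{BDC} J. Bretagnolle and D. Dacunha-Castelle, \emph{Application de l'\'etude de certaines formes lin\'eaires al\'eatoires au plongement d'espaces de Banach dans des espaces $L^p$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 437--480.
\bibitem{DC} D. Dacunha-Castelle, \emph{Variables al\'eatoires \'echangeables et espaces d'Orlicz}, S\'eminaire Maurey--Schwartz 1974--1975, Exp. X--XI, \'Ecole Polytechnique, Paris.
\bibitem{Davis} B. Davis, \emph{On the integrability of the martingale square function}, Israel J. Math. \textbf{8} (1970), 187--190.
\bibitem{GL} S. Guerre and M. Levy, \emph{Espaces $l^p$ dans les sous-espaces de $L^1$}, Trans. Amer. Math. Soc. \textbf{279} (1983), 611--616.
\bibitem{JO} W. B. Johnson and E. Odell, \emph{Subspaces and quotients of $l_p\oplus l_2$ and $X_p$}, Acta Math. \textbf{147} (1981), 117--147.
\bibitem{JZ} W. B. Johnson and M. Zippin, \emph{Subspaces and quotient spaces of $(\sum G_n)_{l_p}$ and $(\sum G_n)_{c_0}$}, Israel J. Math. \textbf{17} (1974), 50--55.
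\bibitem{KP} M. I. Kadec and A. Pe{\l}czy\'nski, \emph{Bases, lacunary sequences and complemented subspaces in the spaces $L_p$}, Studia Math. \textbf{21} (1962), 161--176.
\bibitem{Krivine} J.-L. Krivine, \emph{Sous-espaces de dimension finie des espaces de Banach r\'eticul\'es}, Ann. of Math. (2) \textbf{104} (1976), 1--29.
\bibitem{KM} J.-L. Krivine and B. Maurey, \emph{Espaces de Banach stables}, Israel J. Math. \textbf{39} (1981), 273--295.
\bibitem{KW} S. Kwapie\'n and W. A. Woyczy\'nski, \emph{Random series and stochastic integrals: single and multiple}, Birkh\"auser, Boston, 1992.
\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces I. Sequence spaces}, Springer, Berlin, 1977.
\bibitem{Maurey} B. Maurey, \emph{Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$}, Ast\'erisque \textbf{11} (1974).
\bibitem{Mosco} U. Mosco, \emph{Convergence of convex sets and of solutions of variational inequalities}, Adv. Math. \textbf{3} (1969), 510--585.
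\bibitem{Odell} E. Odell, \emph{On quotients of Banach spaces having shrinking unconditional bases}, Illinois J. Math. \textbf{36} (1992), 681--695.
\bibitem{Pel} A. Pe{\l}czy\'nski, \emph{Banach spaces on which every unconditionally converging operator is weakly compact}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{10} (1962), 641--648.
\bibitem{Rosenthal} H. P. Rosenthal, \emph{On subspaces of $L^p$}, Ann. of Math. (2) \textbf{97} (1973), 344--373.
\bibitem{Sion} M. Sion, \emph{On general minimax theorems}, Pacific J. Math. \textbf{8} (1958), 171--176.
\bibitem{Tsirelson} B. S. Tsirelson, \emph{Not every Banach space contains an imbedding of $l_p$ or $c_0$}, Funct. Anal. Appl. \textbf{8} (1974), 138--141.
\end{thebibliography}
\end{document}
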